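\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\cut}{\backslash\backslash}
\newcommand{\calT}{\mathcal{T}}

\title{A quintic upper bound on Reidemeister moves for each link type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each link type $K$ in the 3-sphere, we prove that any two diagrams of $K$ with at most $c$ crossings are related by $O_K(c^5)$ Reidemeister moves. This improves Lackenby's polynomial bound, whose degree depends on $K$ and exceeds fifteen million for the figure-eight knot. For the unknot, it lowers the degree from eleven to five.
\end{abstract}
\maketitle

\section{Introduction}

How many Reidemeister moves are needed to relate two diagrams of a link? For the unknot, Hass and Lagarias \cite{HL} gave a bound that is exponential in the number $c$ of crossings, and Lackenby \cite{L15} reduced it to $(236c)^{11}$. For arbitrary links, Coward and Lackenby \cite{CL} gave a tower of exponentials. Lackenby \cite{L} has recently shown that every link type has a polynomial bound. The degree of his polynomial grows exponentially with the length of a hierarchy for the link exterior. It is $299666$ for torus knots and $15460896$ for the figure-eight knot. We show that degree five is always enough.

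\begin{theorem}\label{main}
For each link type $K$ in the 3-sphere, there is a constant $C_K$ such that any two diagrams of $K$, with $c_1$ and $c_2$ crossings, are related by at most
$$C_K(c_1+1)^5+C_K(c_2+1)^5$$
Reidemeister moves. The intermediate diagrams have at most $C_K(c_1+c_2+1)^2$ crossings.
\end{theorem}

We reduce this to boundedly many applications of the next result, whose constants are absolute.

\begin{theorem}\label{slide}
Consider a diagram, with at most $c$ crossings and at most $c$ components, of a link $L\sqcup J$, where $J$ is a knot. Let $\beta$ be an arc from $J$ to $L$ in one region of the diagram. Suppose that $J$ bounds a disc whose interior misses $L\cup\beta$. Then the diagram of $L$ and the diagram of the band sum of $L$ and $J$ along $\beta$ are related by $O(c^5)$ Reidemeister moves, through diagrams with $O(c^2)$ crossings.
\end{theorem}

Taking $L$ to be a small round circle gives the following.

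\begin{corollary}
Every diagram of the unknot with $c$ crossings can be untangled by $O(c^5)$ Reidemeister moves.
\end{corollary}

Hass and Nowik \cite{HN} found unknot diagrams that require quadratically many moves. So the best exponent valid for all link types lies between $2$ and $5$. We do not determine it, and we do not estimate $C_K$.

\subsection{Outline of the proof}
As in \cite{L}, we use a hierarchy to build a handle structure through which $K$ can be isotoped, and we use exchange moves to simplify exponentially large surfaces. In \cite{L} the surfaces of the hierarchy are simplified in turn, and each one raises the size of the picture to a power. We separate the two tasks.

First we show, without moving the link, that the 1-skeleton of a fixed handle structure can be added to any diagram of $K$ using $O(c)$ crossings. The reason is that the part of a least weight surface lying deep inside stacks of parallel normal discs is topologically trivial. The 2-handles may still be exponentially large, and Theorem \ref{slide} is used to slide across them.

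To prove Theorem \ref{slide}, we put the disc in the rectangular form of Dynnikov and Prasolov \cite{DP1,DP2} and cancel its 2-valent vertices, a method that goes back to Birman and Menasco \cite{BM} and Dynnikov \cite{D}. We group the cancellations into \emph{rounds} and prove three facts.
\begin{enumerate}
\item A round costs $O(c^3)$ Reidemeister moves, however many cancellations it contains.
\item A least weight disc can be cut recursively into single cells, along graphs of length $O(c)$, with recursion depth $O(c)$.
\item Once the regions of such a graph have been simplified, their union can be simplified in $O(c)$ rounds.
\end{enumerate}
So $O(c^2)$ rounds suffice. Fact (2) replaces the analysis of Euclidean subsurfaces in \cite{L15,L}. Its proof uses Brouwer's theory of plane homeomorphisms.

\subsection{Structure of the paper}
Sections \ref{normal} and \ref{hier} construct the handle structure. Facts (2), (1) and (3) are proved in Sections \ref{cuts}, \ref{rect} and \ref{reduce} respectively. We prove Theorem \ref{slide} in Section \ref{sliding} and Theorem \ref{main} in Section \ref{final}.

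\subsection{Notation}
All 3-manifolds lie in $S^3$, and $M\cut F$ denotes $M$ cut along $F$. A \emph{pattern} is a graph $P\subset\partial M$, and a set is \emph{clean} if it misses $P$. The terms pattern-isotopy, boundary-irreducible, boundary-incompressible, simple and JSJ refer to the pattern, as in \cite{M} and \cite[Section 2]{L}. An incompressible clean annulus is \emph{inessential} if it is parallel to an \emph{almost clean} annulus in $\partial M$, meaning one that meets $P$ only in core curves. Two surfaces are \emph{strongly equivalent} if they differ by a homeomorphism whose restriction to $\partial M$ is pattern-isotopic to the identity. Implied constants may depend on $K$ in Sections \ref{hier} and \ref{final}, and are absolute in Sections \ref{cuts}--\ref{sliding}.

\section{Normal surfaces}\label{normal}

\subsection{Parallel cells}\label{parallel}
Let $F$ be a two-sided normal surface in a connected 3-manifold $M$ with $t$ tetrahedra. Its triangles and squares are its \emph{cells}, and the cells of one type form a \emph{stack}. The region between consecutive cells of a stack is a \emph{gap}. The other regions into which $F$ cuts the tetrahedra are the \emph{guts}. Every vertex of the triangulation lies in the guts. The gaps form an $I$-bundle, the \emph{parallelity bundle} of \cite{L09}. A \emph{wall} is an annulus or square that is properly embedded in $M\cut F$ and is a union of fibres of this bundle.

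Let $\tilde F\subset\partial(M\cut F)$ be the two copies of $F$, one for each transverse direction. For a cell $x$ of $\tilde F$, let $\tau x$ be the next cell of its stack in the given direction, if there is one, carrying the same direction. Only $O(t)$ cells have no image. If two adjacent cells have images, these are adjacent. So $\tau$ is an orientation-preserving embedding $\Omega_1\to\tilde F$, where $\Omega_1$ is the interior, in $\tilde F$, of the union of the cells that have images. It has no periodic points. Write $\Omega_k$ for the domain of $\tau^k$. Frontier curves and arcs of such open sets are pushed slightly inside when we use them as ends of walls.

We need one variation. We may \emph{select} some edges not lying in $\partial M$, and treat a small disc about each point of $F$ on a selected edge as a separate cell. The discs on one edge form a stack. This section applies with either convention.

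\subsection{Exchanging subsurfaces}
Fix positive reals $\omega_j$, one for each type of triangle or square, that are linearly independent over $\mathbb Q$. A normal surface is \emph{minimal} in a class of surfaces if it has least weight in the class and, subject to this, its normal coordinates $x_j$ minimise $\sum\omega_jx_j$. The next lemma is a variant of the exchange arguments of Jaco and Tollefson \cite{JT}.

\begin{lemma}\label{exchange}
Let $F$ be minimal in a class $\mathcal C$. Let $A$ be a wall whose ends cut off disjoint subsurfaces $E,E'$ of $\tilde F$. Suppose that $E\cup A\cup E'$ cuts off a region $Q$ of $M\cut F$ with $Q\cap\tilde F=E\cup E'$. Suppose also that replacing either of $E,E'$ by $A$ and a parallel copy of the other gives a surface in $\mathcal C$. Then $Q$ contains all of the guts or none of them.
\end{lemma}

\begin{proof}
The two new surfaces are normal, and their coordinates are those of $F$ plus and minus the same integer vector. By minimality this vector is zero. Hence a fibre running through a stack of triangles or squares and missing $A$ meets $E$ and $E'$ equally often. So the guts at its two ends are both inside $Q$ or both outside. Thus all the guts of one tetrahedron lie on the same side. Adjacent tetrahedra share a vertex, and the lemma follows.
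\end{proof}

For the rest of this section, $(M,P)$ is irreducible and boundary-irreducible, and $P$ is simplicial. The surface $F$ is \emph{essential}: it is incompressible and boundary-incompressible, and no component is a sphere or a boundary-parallel disc meeting $P$ at most twice. Such a surface can be normalised by a pattern-isotopy without increasing its weight \cite[Corollary 3.3.25]{M}. A curve or proper arc in $F$ is \emph{trivial} if it cuts off a clean disc.

\begin{lemma}\label{holes}
Let $F$ be minimal in its pattern-isotopy class. Suppose that $P\ne\emptyset$, or that $M\cut F$ is not an $I$-bundle with horizontal boundary $\tilde F$.
\begin{enumerate}
\item No wall is parallel, by a pattern-isotopy, to a subsurface of $F$.
\item A trivial curve or arc in $\Omega_k$ cuts off a clean disc lying in $\Omega_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace the subsurface by the wall. This does not increase the weight, and it creates a fold whose removal reduces the weight.

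For (2), it suffices to treat $k=1$ and a trivial frontier component of $\Omega_1$. This is an end of a wall $A$. The other end is also trivial, because $F$ is essential. Let $E,E'$ be the clean discs that the ends cut off. If they are nested, replacing the larger by $A$ and the smaller reduces the weight as in (1). So $E\cup A\cup E'$ cuts off a clean ball $Q$, and Lemma \ref{exchange} applies. If $Q$ contained all the guts, then $P$ would be empty and $M\cut F$ would be an $I$-bundle. So $Q$ lies in the parallelity bundle, and $E\subset\Omega_1$.
\end{proof}

\subsection{The heavy part of a surface}
Call $F$ \emph{suitable} if it is essential and the following hold.
\begin{enumerate}
\item[(S1)] Every essential clean annulus can be pattern-isotoped so that its boundary misses $\partial F$.
\item[(S2)] If $M\cut F$ is an $I$-bundle with horizontal boundary $\tilde F$, then $P\neq\emptyset$ and $M$ is a solid torus or $T^2\times I$.
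\item[(S3)] Either (a) every essential torus can be isotoped off $F$, and every incompressible torus of $\partial M$ that meets $F$ is clean; or (b) $M$ is Seifert fibred with planar base and $F$ is a vertical annulus joining two different boundary tori.
\end{enumerate}
Let $H_k\subset F$ be the set of points that lie in $\Omega_k$ for both transverse directions. The next proof resembles the bounds on chains of essential annuli in \cite{CoL,BCSZ}.

\begin{proposition}\label{heavy}
Let $F$ be suitable and minimal in its strong equivalence class. There is an integer $k$, bounded in terms of the topology of $F$ and $|F\cap P|$ only, such that each component of $H_k$ is a clean disc meeting $\partial F$ in at most one arc.
\end{proposition}

\begin{proof}
We consider only $k>|F\cap P|+2|F|$. Since $\tau$ has no periodic points, $H_k$ is then clean and contains no whole component of $F$. By Lemma \ref{holes}(2), it suffices to find a bounded $k$ for which the frontier of $H_k$ is trivial.

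In case (b), no wall ends on a core curve of $F$. If both its ends lay on one side of $F$, we could replace the annulus between them by the wall and reduce the weight. If they lay on opposite sides, the wall would cut off a region containing the vertices of one boundary torus but not those of the other, contrary to Lemma \ref{exchange}. Here we use that vertical annuli joining the same two boundary curves are strongly equivalent, because the base is planar.

Transversely orient $F$. Let $S_k^\pm$ be the set of points of $H_k$ whose next point in the direction $\pm$ also lies in $H_k$. The sets $S_k^+$ and $S_k^-$ form the horizontal boundary of a sub-bundle of the parallelity bundle. Consider the sequence $H_k\supset S_k^+\supset H_{k+1}\supset S_{k+1}^+\supset\cdots$. Its frontier components may be taken disjoint, so the non-trivial ones fall into boundedly many isotopy classes. Each class occurs for an interval of terms, since between parallel frontier components of two terms lies one for each intermediate term. The same holds for the minus sign. So, for some bounded $k$, the sets $H_k$, $S_k^+$ and $S_k^-$ have the same set of non-trivial frontier classes. Suppose that this set is not empty.

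The frontier of the sub-bundle consists of disjoint walls. Each class is an end of such a wall on each side of $F$, and the other end of this wall is again in one of the classes. Following walls and crossing $F$, we obtain a closed circuit. Take parallel copies of its walls, with the multiplicities in the circuit, and join them up in order in a neighbourhood of $F$. Doubling if necessary, we obtain an embedded two-sided torus or clean annulus $T$. It is cut by $F$ into pieces isotopic to walls with non-trivial ends.

By Lemma \ref{holes}(1), no piece is parallel into $F$. The usual innermost disc and outermost arc arguments now show that $T$ is incompressible and cannot be isotoped off $F$. If $T$ is an annulus, then $\partial T$ and $\partial F$ form no clean bigon: boundary-incompressibility would make the adjacent wall parallel into $F$. So, by (S1) and (S3), $T$ is parallel to a clean boundary torus or to an almost clean annulus. In the second case the annulus contains a circle of $P$, since the arcs $T\cap F$ are non-trivial.

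By Lemma \ref{holes}(1) and boundary-incompressibility, $F$ meets the region of parallelism in vertical annuli or discs. So it cuts this region into products $Q$ to which Lemma \ref{exchange} applies. Together these contain a boundary torus or a circle of $P$, and hence a vertex. Therefore one of them contains all the guts, and $M\cut F$ is an $I$-bundle. Now use (S2). The manifold $M$ is not $T^2\times I$, since $Q$ meets only one boundary component. So $M$ is a solid torus, $F$ consists of meridian discs, and all of $P$ lies in the almost clean annulus. But then the arcs $T\cap F$ are trivial, a contradiction.
\end{proof}

\section{Hierarchies}\label{hier}

\subsection{Short complexes}
Fix a non-split link $K$, and let $D$ be a diagram of it with $c\geq1$ crossings. Triangulate the projection sphere with $O(c)$ triangles and bounded valence, so that $D$ lies in the 1-skeleton. View $S^3$ as the suspension of this sphere. Give it a triangulation $\calT$ with boundedly many tetrahedra over each triangle and with $K$ as a subcomplex. A polyhedron is \emph{bounded} if it misses the two suspension points and is a subcomplex of a subdivision of $\calT$ with boundedly many simplices in each tetrahedron. The bounds never depend on $D$.

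We consider 2-dimensional polyhedra $X\subset S^3$, each with a graph $P\subset X$ that contains $K$ and the non-manifold points of $X$. The \emph{faces} are the components of $X-P$. The \emph{chambers} are the components of $S^3\cut X$, with the pattern given by $P$.

Call $X$ \emph{short} if, for every $D$, it can be placed as follows by an orientation-preserving homeomorphism of $S^3$ taking $K$ to the link given by $D$. There is a bounded polyhedron $R\subset X$ that contains a neighbourhood of $P$ in $X$, and $X-R$ is a union of open discs. These discs may be arbitrarily large.

In the complexes below, every component contains a component of $K$ or a torus that is incompressible in the exterior of $K$. Hence the exterior of $R$ is irreducible. The chambers that we cut are irreducible and boundary-irreducible, by \cite[Lemma 3.1]{L}.

\begin{lemma}\label{triang}
Let $N$ be a chamber of a short complex. After an isotopy fixing $R$, we can triangulate $N$, with simplicial pattern, so that the triangulation is bounded outside regular neighbourhoods of certain disjoint edges, called \emph{cores}. These neighbourhoods miss $P$ and meet $\partial N$ in discs about the ends of the cores.
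\end{lemma}

\begin{proof}
Remove a bounded regular neighbourhood of $R$. The rest of $X$ is a system of discs. Subdivide so that their boundary is normal and meets each boundary triangle at most once, and take the whole boundary 1-skeleton as pattern. Make the discs minimal. By Lemma \ref{holes}(2), each component of their parallelity bundle is $\Delta\times I$ for a disc $\Delta$. The remainder of $N$ has boundedly many pieces in each tetrahedron. Cone $\Delta$ from a central point, and triangulate $\Delta\times I$ accordingly. Its central edge is a core. We choose the cone structure so that the neighbourhood of the core fills all but a thin collar of $\partial\Delta\times I$.
\end{proof}

\subsection{Adding a surface}
A parallel copy of a union of faces can be added to a short complex, and the result is short: take a parallel copy of the corresponding part of $R$. The main step is the following.

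\begin{proposition}\label{add}
Let $X$ be short. Let $N$ be a chamber that does not lie on both sides of any face, and let $F$ be a suitable surface in $N$. Then $X\cup F$, with the graph $P\cup\partial F$, is short.
\end{proposition}

\begin{proof}
Triangulate $N$ by Lemma \ref{triang}, and select the cores as in Section \ref{parallel}. Replace $F$ by a minimal strongly equivalent surface. This changes $X\cup F$ by a homeomorphism of $S^3$. Let $k$ be given by Proposition \ref{heavy}. Each stack has at most $2k+2$ cells outside $H_{k+1}$.

Remove from $F$ the components of $H_k$ that meet $\partial F$, and call the result $F'$. Each removed component is a clean disc meeting $\partial F$ in one arc. So we can push $\partial N$ across these discs by an isotopy of $S^3$ that fixes $P$ and the other faces. In the resulting copy of $X\cup F$, the surface $F$ is replaced by $F'$, and the faces of $N$ are replaced by $\partial(N\cut F)-\tilde F'$.

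Consider the part of the parallelity bundle that runs between two points of $H_k$. By Lemma \ref{holes}(2), each of its components is $\Delta\times I$, where $\Delta$ is a disc meeting $\partial F$ in at most one arc. It meets $\partial(N\cut F)$ in one or two discs, which miss $P$ and, when shrunk slightly, $\partial F'$. The rest of $\partial(N\cut F)$ has boundedly many cells in each tetrahedron of $N$, and so does $F'-H_k$. Delete from these sets the discs lying in the neighbourhoods of the cores. What remains is bounded and has complement a union of discs. Together with the old $R$ on the other faces, it is the required polyhedron.
\end{proof}

\subsection{A short hierarchy}
We use the following output of Matveev's hierarchy \cite[Section 6.5]{M}, in the form established in \cite[Section 3]{L}. It is steps (3) and (4) of the procedure there; see the proof of Theorem 3.6 and Remark 3.7 of that paper.

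\begin{theorem}\label{hyp}
A hyperbolic link exterior, with empty pattern, can be cut by a sequence of essential surfaces into balls and solid tori with clean longitudes. No chamber contains an essential torus or lies on both sides of a face. The first surface is not a union of fibres or semi-fibres. Each surface is one of the following:
\begin{enumerate}
\item a clean annulus parallel to an annulus in the boundary;
\item two copies of an annulus joining the ends of a chamber $T^2\times I$, where the chamber is simple or its pattern is a non-empty union of curves parallel to the boundary of the annulus;
\item the JSJ annuli of a chamber, or a surface in a simple chamber, where in both cases the incompressible boundary tori of the chamber are clean.
\end{enumerate}
\end{theorem}

Each of these surfaces preserves shortness. In (1), boundary-irreducibility forces the boundary curves to be peripheral in their faces, so the annulus is a parallel copy of a union of faces. In (2), one annulus is suitable and the other is a parallel copy. In (3), (S1) and (S3) are immediate. For (S2), note that such a bundle has toral boundary, so the chamber is a solid torus, a collar or the whole exterior.

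\begin{proposition}\label{short}
There is a short complex whose chambers are balls and whose faces are discs.
\end{proposition}

\begin{proof}
We add surfaces in steps. After each non-separating surface we add a parallel copy, so that no chamber to be cut lies on both sides of a face.

\emph{Step 0.} Start with the boundary of a thin tube about $K$, a meridian disc for each component, and annuli joining $K$ to its longitudes. This is short, since the blackboard framing can be corrected by one twist at each self-crossing. If $K$ is the unknot, go to Step 5. If it is the Hopf link, go to Step 4.

\emph{Step 1.} Add a torus parallel to each boundary component of the exterior. Then add the JSJ tori, which are suitable, and a parallel copy of each. The chambers outside the tubes are now hyperbolic pieces and Seifert pieces, both with clean boundary, and \emph{collars} $T^2\times I$.

\emph{Step 2.} Each hyperbolic piece is homeomorphic to a link exterior \cite{B}. Cut it by Theorem \ref{hyp}.

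\emph{Step 3.} Each Seifert piece has planar base and at most two exceptional fibres \cite{B}. While it has two boundary tori, cut along a clean vertical annulus joining them. These annuli are suitable, since all essential clean annuli are vertical. If two exceptional fibres remain, make the boundary clean, if necessary, by adding a parallel torus and hence a new collar. Then separate the two fibres by two parallel vertical annuli, which are suitable by (S3)(a). Each exceptional fibre now lies in a solid torus whose pattern consists of circles. This is simple, and we cut it along a meridian disc meeting the pattern minimally.

\emph{Step 4.} Each boundary torus of a collar now has non-empty pattern, and its faces are discs or essential annuli. Split the collar by a middle torus. Cut each half, in turn, along an annulus that joins its ends and meets the pattern minimally. If the outer end of that half has annular faces, give the annulus their slope. The middle torus is clean or carries only parallel circles, so an essential clean annulus must have a boundary curve in an outer annular face. Hence (S1) holds and these annuli are suitable.

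\emph{Step 5.} All chambers are now balls or solid tori. All faces are discs or annuli, and each annular face is longitudinal in the two adjacent solid tori. Form a graph with a vertex for each solid torus and an edge for each annular face.

If this graph has a cycle, add to $P$ an arc across one face of the cycle. The new complex is short, for the following reason. The polyhedron $R$ contains a bounded arc across this face with the prescribed endpoints. It differs from the chosen arc by Dehn twists. These are realised by twisting along a torus made from one clean annulus in each solid torus of the cycle, and this preserves $X$ and $P$.

If the graph is a forest, some solid torus has at most one annular face. It is simple, and we cut it along a meridian disc meeting the pattern minimally. Either operation removes an edge or a vertex of the graph, so eventually only balls remain. Their faces are discs, by boundary-irreducibility.
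\end{proof}

\section{Cutting up a normal disc}\label{cuts}

In this section, $\tilde F$ is a disjoint union of discs, divided into $W$ triangles and squares, with a map $\tau$ as in Section \ref{parallel}. We assume that $\Omega_1$ misses $\partial\tilde F$ and that its components are open discs. Let $e$ bound both the length of $\partial\tilde F$ and the number of cells with no image.

A \emph{piece} is an open disc that is a union of open cells, edges and vertices. Its \emph{perimeter} is the number of sides of its cells that lie on its frontier. A piece has a \emph{$(g,d)$-decomposition} if it is a single cell, or if $d\geq1$ and a connected graph containing its frontier cuts it into pieces of total perimeter at most $g$, each with a $(g,d-1)$-decomposition.

\begin{proposition}\label{decomp}
Every piece of perimeter $O(e)$ has an $(O(e),O(\log W))$-decomposition.
\end{proposition}

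\subsection{Plates and periods}
The \emph{height} $h(x)$ of a cell is the largest $k$ for which $\tau^kx$ exists. A \emph{plate of level $k$} is a component of $\Omega_k$, where $\Omega_0$ is the interior of $\tilde F$. Plates are pieces, because the components of an intersection of open discs in the plane are open discs. A plate lies in one plate of each lower level, called its \emph{ancestor}.

An integer $1\le\delta\le k$ is a \emph{period} of a plate $U$ of level $k$ if $\tau^\delta U$ meets $U$. In that case $U\cup\tau^\delta U$ is connected, and so lies in the ancestor of level $k-\delta$. We call $U$ \emph{good} if it has no period $\delta\le k/100$.

\begin{lemma}\label{good}
A good plate $U$ of level $k$ has perimeter $O(e)$, and contains $O(e)$ cells of height less than $10k+10$.
\end{lemma}

\begin{proof}
Map a cell $x$ of $U$ to the cell $\tau^{h(x)}x$, which has no image. Two cells with the same value differ by a power of $\tau$, so their heights differ by more than $k/100$. This proves the second claim. A frontier side not in $\partial\tilde F$ has a cell $x'$ of height $j<k$ outside it. Map this side to the corresponding side of $\tau^jx'$. If two sides have the same value, their inner cells differ by a power of $\tau$, so their values of $j$ differ by more than $k/100$. This proves the first claim.
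\end{proof}

We use Brouwer's lemma in the following form \cite{Br}, \cite[Proposition 1.3]{F}. If $f$ is an orientation-preserving homeomorphism of the plane without fixed points, and an arc $\lambda$ misses $f\lambda$, then it misses $f^i\lambda$ for all $i\geq1$.

\begin{lemma}\label{brouwer}
Let $\sigma$ be an orientation-preserving embedding, without fixed points, of an open disc $U\subset\mathbb R^2$ into $\mathbb R^2$. Let $V\subset U$ be open and connected, with $\sigma V\subset U$. Let $\Lambda\subset V$ be path-connected, with $\sigma\Lambda\cap\Lambda=\emptyset$. If $x\in\Lambda$ and $\sigma x,\dots,\sigma^ix\in V$, where $i\geq1$, then $\sigma^ix\notin\Lambda$.
\end{lemma}

\begin{proof}
Otherwise, join $x$ to $\sigma^ix$ by an arc $\lambda\subset\Lambda$. Choose a compact connected set $C\subset V$ containing $\lambda$ and all the points $\sigma^jx$ with $j\le i$. Choose a closed disc $E\subset U$ containing $C\cup\sigma C$, and extend $\sigma|_E$ to a homeomorphism $f$ of the plane. The component of the complement of the fixed set of $f$ that contains $E$ is invariant, and its universal cover is a plane. Lift $E$, and lift $f$ so that it agrees with $\sigma$ on the lift of $C$. This lift of $f$ has no fixed points, and the lift of $\lambda$ contradicts Brouwer's lemma.
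\end{proof}

\subsection{Distance to the frontier}

\begin{lemma}\label{radius}
Let $U$ be a good plate of level $k$. Let $x$ be a cell of $U$ that lies in no good plate of level at least $\max(2k,1)$. Then $x$ is joined to the frontier of $U$ by an edge path of length $O(e)$.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the frontier of $U$ and the closed cells of $U$ with height less than $10k+10$. It has $O(e)$ edges by Lemma \ref{good}. It is connected, since its complement in $U$ consists of open discs. So it suffices to join $x$ to $Z$, and we may assume that $h(x)\geq10k+10$.

Write $U_m$ for the plate of level $m$ containing $x$. None of $U_{2k},\dots,U_{h(x)}$ is good. In particular $k\geq50$, and $U_{2k}$ has a period $g\le k/50$. Put $\sigma=\tau^g$ and $V=U_{\lceil3k/2\rceil}$. Then $\sigma V\subset U$, so Lemma \ref{brouwer} applies to $U$ and $V$.

\emph{Step 1. Each $U_m$ with $2k\le m\le h(x)$ has period $g$.} Suppose that $U_{m-1}$ does, and let $\delta\le m/100$ be a period of $U_m$. Put $d=\gcd(g,\delta)$. As in the theorem of Fine and Wilf \cite{FW}, one can pass from $0$ to $d$ within $[0,g+\delta]$ by steps $\pm g$ and $\pm\delta$. The corresponding translates of $U_{m-1}$ form a connected set. This lies in the ancestor of level $m-1-g-\delta$, and hence in $V$. So $d$ is a period of $U$, and therefore $d>k/100\geq g/2$. Hence $d=g$, and $\delta=ig$ for some $i$. The translates $\sigma^jU_{m-1}$ with $j\le i$ lie in $V$. Lemma \ref{brouwer}, with $\Lambda=U_m$, now shows that $\sigma U_m$ meets $U_m$.

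It follows that $x,\sigma x,\sigma^2x,\dots$ stay in $V$ until they reach a cell of $Z$.

\emph{Step 2. Bricks.} Each component of $V-Z$ is mapped by $\sigma$ either into $V$ or outside it. The \emph{bricks} of order $0$ are the components mapped outside, together with the open cells of $Z$ in $V$. The bricks of order $j+1$ are the components of $(V-Z)\cap\sigma^{-1}b$, for bricks $b$ of order $j$. Bricks are pieces, they partition the cells of $V$, and each is disjoint from its image. The cell $x$ is a brick. Call a brick \emph{regular} if its closure misses $Z$. Then $\sigma$ maps each regular brick onto a brick.

Each frontier side of a brick is carried to an edge of $Z$ by some power of $\sigma$, with its inner cell staying in $V$. Let $\Lambda$ be a union of bricks that is connected across edges and has no cell in common with $\sigma\Lambda$. By Lemma \ref{brouwer}, no two frontier sides of its bricks are carried to the same side of an edge of $Z$. So these bricks have total perimeter $O(e)$.

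\emph{Step 3. Closing up.} We may assume that $x$ is regular. Take $\Lambda$ as above, consisting of regular bricks, containing $x$, and maximal. If it shares an edge with an irregular brick, then Step 2 gives a path of length $O(e)$ from $x$ to $Z$. Suppose that it does not.

By maximality, each neighbouring brick $b$ satisfies $\sigma b\subset\Lambda$ or $b\subset\sigma\Lambda$. It cannot satisfy both, by Lemma \ref{brouwer} with $i=2$. Regard $\Lambda$ as a 2-chain, and let $\gamma$ be the part of $\partial\Lambda$ adjacent to bricks of the first kind. The map $\sigma$ carries these edges bijectively to the other edges of $\partial\Lambda$, exchanging inside and outside. So $\partial\Lambda=\gamma-\sigma\gamma$. Thus the 0-chain $\partial\gamma$ is invariant under $\sigma$, and it vanishes because $\sigma$ has no periodic points. Hence $\gamma=\partial Y$ for a 2-chain $Y$ in the disc $V$, and $\Lambda=Y-\sigma Y$. The coefficients on the right sum to zero, which is a contradiction.
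\end{proof}

\subsection{Balanced cuts}
We define a rooted tree of \emph{nodes} in each component of $\tilde F$. The root is the plate of level $0$. If a node $U$ is a good plate of level $k$, its children are the maximal good plates in $U$ of level at least $\max(2k,1)$, together with the remaining cells of $U$. These single cells are leaves. The tree has depth $O(\log W)$, and each node has perimeter $O(e)$. Each frontier edge of a child lies on the frontier of $U$ or on one of the single cells. So, by Lemma \ref{radius}, it is within distance $O(e)$ of the frontier of $U$.

The following is a version of the separator argument of Lipton and Tarjan \cite{LT}.

\begin{lemma}\label{sep}
Let $U$ be a node that is not a leaf, and let $\nu$ be a probability measure on the cells of $\tilde F$. There is a connected graph $\Gamma$ with $O(e)$ edges, containing the frontier of $U$, such that each component of $U-\Gamma$ lies in a child or has measure at most $1/2$.
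\end{lemma}

\begin{proof}
Take a forest of shortest paths to the frontier of $U$. Form the union of the frontiers of the children and the forest paths from their vertices. Its non-forest edges inside $U$ are dual to a tree on its complementary regions in $U$. Choose a region $f$ such that each branch of this tree at $f$ has measure at most $1/2$. The branches are cyclically ordered about $f$. They can be split into at most three consecutive groups, each of measure at most $1/2$. Three forest paths from the frontier of $f$ separate these groups. Let $\Gamma$ consist of these paths, the frontier of $U$, and the frontier of the child containing $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decomp}]
We cut each piece $Y$ by the following two operations alternately.

For the first, let $\nu$ be proportional to the number of cells in $Y$, and let $U$ be the smallest node containing $Y$. Cut along $\Gamma$. Each new piece has at most half the cells of $Y$, or lies in a child of $U$.

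For the second, let $\nu$ be proportional to the number of frontier sides of $Y$, and let $U$ be the smallest node of measure more than $1/2$. If $U$ is a single cell, the perimeter $p$ of $Y$ is less than $8$ and we do nothing. Otherwise every complementary region of $\Gamma$ has measure at most $1/2$. So $\Gamma$ meets the frontier of $Y$, and cuts $Y$ into pieces of perimeter at most $p/2+O(e)$.

Hence all perimeters stay $O(e)$. The first operation can be applied only $O(\log W)$ times along any branch.
\end{proof}

\section{Rectangular discs}\label{rect}

\subsection{Grid links}
Let $\mathbb T=S^1_\theta\times S^1_\phi$. Its circles with constant $\phi$ are \emph{rows}, and those with constant $\theta$ are \emph{columns}. A \emph{grid link} is a finite subset of $\mathbb T$ meeting each row and column in zero or two points. It defines a link in the join $S^3=S^1_\theta*S^1_\phi$, with one edge for each point. This is an arc presentation with either circle as binding \cite{C,D}. We view it in $\mathbb R^3$ by stereographic projection.

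An isotopy of a link made of $n$ arcs is \emph{tame} if each arc traces a semialgebraic family of bounded complexity. Examples are rotating pages, moving vertices along the binding in order, and changing the direction of projection.

\begin{lemma}\label{tame}
A tame isotopy is realised by $O(n^3)$ Reidemeister moves, through diagrams with $O(n^2)$ crossings. If, when $m$ of the arcs are ignored, the picture changes only by a planar isotopy, then $O(mn^2)$ moves suffice.
\end{lemma}

\begin{proof}
After a small perturbation, each move occurs when at most three arcs are in special position. By B\'ezout's theorem, each triple contributes boundedly many moves and each pair contributes boundedly many crossings.
\end{proof}

\subsection{The cost of a round}
Two rows of a grid link are \emph{linked} if their pairs of $\theta$-coordinates interleave or share a value. A \emph{round} is a motion of the rows, with the columns fixed, in which linked rows never pass each other; or the same with rows and columns interchanged. Thus a round is an arbitrarily long sequence of exchange moves and cyclic permutations in one direction.

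\begin{proposition}\label{round}
If two grid links with $n$ points differ by a round, their diagrams differ by $O(n^3)$ Reidemeister moves, through diagrams with $O(n^2)$ crossings.
\end{proposition}

\begin{proof}
Suppose that the rows move. Make $S^1_\theta$ the horizontal unit circle, so that each row is an arc in a page with this binding. By a tame isotopy, compress the pages with $\phi\neq0$ into a thin wedge above the unit disc, and place each arc over its straight chord. The diagram now depends only on which of each two linked chords is higher. We record this by directing upwards the edges of the graph of linked pairs. A round repeatedly moves a highest chord to the bottom, or the reverse.

Let $C$ be a connected set of chords, and let $C'$ be the set of other chords linked to $C$. Suppose that all edges between them point into $C$. We claim that these edges can all be reversed using $O(|C'|n^2)$ moves.

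Since $C$ is connected, every chord outside $C\cup C'$ lies in one of the lunes cut off by the convex hull of $C$. Each chord of $C'$ meets at most two lunes. Put $C$ in pages just above the unit disc, and the other chords just below. By a homothety, shrink the tangle over each lune into a tiny ball centred on the unit circle, extending its ends radially. This is a planar isotopy. Now rotate everything except $C$ through a full turn about the unit circle, starting downwards. Halfway through, move $C$ vertically to lie below the original position of the rest. This does not alter the projection of $C$.

During the rotation, each tiny ball makes a full turn about the circle. We instead let a smaller concentric ball, containing the tangle, make a full turn about the vertical axis. The two loops in $SO(3)$ are homotopic, and we spread the homotopy across the shell between the balls. This is a tame isotopy. Apart from $O(|C'|)$ arcs, the picture changes by a planar isotopy. So Lemma \ref{tame} proves the claim.

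Fix a root in each component of the graph. Let $C$ be the set of chords reachable from the root along directed edges. If it is not the whole component, apply the claim. Afterwards $C\cup C'$ is reachable. The successive sets $C'$ are disjoint, so after $O(n^3)$ moves every chord is reachable from its root. Each reversal has the same effect as moving the chords of $C$ to the bottom one at a time.

The final orientation is the same for both grid links (compare \cite{P}). Indeed, suppose that two such orientations are related by moving each chord $a$ from top to bottom a net number $w(a)$ of times. Then $w$ is non-decreasing along directed edges of the first orientation and non-increasing along those of the second. So $w$ is constant on each component, and the orientations agree.
\end{proof}

\subsection{Cancellation}
A \emph{rectangular disc} is a disc $F$ tiled by squares, with the following data \cite{DP1}. Its vertices are distinct rows and columns, alternating along edges, so that each edge determines a point of $\mathbb T$. Each tile is assigned a rectangle in $\mathbb T$ whose corners are its four edges. We also carry a grid link $L$. It shares one row $s_0$ with $\partial F$, and no other row or column with $F$. We require the following.
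\begin{enumerate}
\item[(R1)] Distinct edges are distinct points, and the two tiles at an interior edge occupy opposite quadrants.
\item[(R2)] A rectangle contains no point of $L$, and no edge other than its corners.
\end{enumerate}
By (R1), interior vertices have even valence. The boundary $\partial F$ is a grid link. Its two points on $s_0$ do not interleave those of $L$. We form the grid link $L\#\partial F$ by splitting $s_0$ into two nearby unlinked rows, each with one point from $L$ and one from $\partial F$.

Let $s$ be an interior vertex of valence two, with neighbours $\theta_1,\theta_2$. Let $s_1,s_2$ be the vertices opposite $s$ in its two tiles. They are distinct, since otherwise (R1) would make the two tiles a sphere. To \emph{cancel} $s$ is to collapse its tiles, identifying the path $\theta_1s_1\theta_2$ with $\theta_1s_2\theta_2$. We allow this unless $s_1$ and $s_2$ both lie on $\partial F$. It is the bigon removal of \cite{DP2}.

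\begin{lemma}\label{cancel}
A cancellation gives a rectangular disc. Any sequence of cancellations at rows, or at columns, changes each of $L$ and $L\#\partial F$ by a single round.
\end{lemma}

\begin{proof}
Let $s$ be a row. Its rectangles are $R_1=I_1\times[s_1,s]$ and $R_2=I_2\times[s,s_2]$, where $I_1,I_2$ are the arcs between $\theta_1$ and $\theta_2$. Consider the blocks of rows $B_1=[s_1,s)$ and $B_2=(s,s_2]$. By (R2) they are disjoint, points in $B_1$ have $\theta\in I_2$, and points in $B_2$ have $\theta\in I_1$. Only the corners of $R_1$ and $R_2$ have $\theta=\theta_i$. Delete $R_1$ and $R_2$, interchange the blocks, and identify the now adjacent rows $s_1$ and $s_2$. No linked rows of either link pass each other, and (R1) is preserved.

Suppose that another rectangle has exactly one horizontal side in $B_2$. Then this side lies over $I_1$. Otherwise it would cover $I_2$, and the rectangle would violate (R1) or (R2) at a corner of $R_2$. The same holds with the indices interchanged. The interchange can affect whether a point lies in a rectangle only if the point is in one block and the rectangle has exactly one side in the other. The point is then one of the identified corners, and it lies in the new rectangle only as a corner. So (R2) is preserved.
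\end{proof}

\section{Reducing a rectangular disc}\label{reduce}

\subsection{Merging reduced pieces}
Consider a piece of a rectangular disc $F$ whose closure misses $\partial F$. Its completion is a \emph{disc diagram}, meaning a contractible planar square complex with a boundary walk. Every 2-valent interior vertex can be cancelled. The result is a disc diagram, possibly pinched, with the same boundary walk.

A disc diagram is \emph{reduced} if it has no 2-valent interior vertex. All interior valences are then at least four, so it is a CAT(0) square complex. We use standard facts about its hyperplanes \cite{S}. They are embedded arcs, any two cross at most once, and a path along the side of one is geodesic. The distance between two vertices is the number of hyperplanes separating them. Hence a reduced diagram of perimeter $p$ has diameter at most $p$ and at most $p^2$ tiles.

\begin{lemma}\label{merge}
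Suppose that a connected graph containing the frontier cuts a piece into pieces of total perimeter $g$, and that these have been reduced. Then the piece can be reduced in $O(g)$ further rounds.
\end{lemma}

\begin{proof}
Choose a spanning forest of the graph, rooted at the frontier. The other interior edges of the graph are dual to a tree. Gluing the reduced diagrams along them creates no interior vertex, and so gives a reduced diagram $Q_0$ of perimeter at most $g$. Walk once around its boundary, starting on the frontier. Whenever the two sides of a forest edge have become consecutive behind us, fold them together and reduce. Let $Q_i$ be the diagram after $i$ steps. The folds are only bookkeeping: each cancellation in $Q_i$ is a cancellation in $F$. No fold closes off a sphere, since $F$ remains a disc.

A fold creates at most one interior vertex $v_0$, and one of its neighbours lies on the boundary. Suppose, inductively, that $v_r$ is the only 2-valent interior vertex, and that one of its neighbours is on the boundary or has valence at least six. When we cancel $v_r$, only its other neighbour $v_{r+1}$ can become 2-valent. This is adjacent to the newly merged vertex, which is on the boundary or has valence at least six. So step $i$ consists of cancellations along a path $v_0,v_1,\dots$. The cancelled tiles form initial segments of the two hyperplanes of $Q_{i-1}$ dual to the folded edges, and the path runs along their sides. Therefore $v_r$ has distance $r$ from $v_0$ in $Q_{i-1}$. In particular, $r\le g$.

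A cancellation removes a bigon between two hyperplanes, and a fold joins two hyperplanes into one. So the number of hyperplanes separating two surviving vertices changes by at most two from $Q_{i-1}$ to $Q_i$. Each cancelled vertex is within distance two of a surviving one, and our position on the boundary moves by one edge per step. Hence there is a constant $C$ with the following property. If $i<j$ and $r-r'\geq C(j-i)$, then operation $r$ of step $i$ and operation $r'$ of step $j$ involve disjoint parts of the diagram. Here a fold counts as part of operation $0$.

Such operations commute. We may therefore perform all the operations in order of $Ci+r$, which takes $O(g)$ values. Operations with the same value commute with each other. By Lemma \ref{cancel}, they form two rounds, one for rows and one for columns.
\end{proof}

Disjoint pieces can be reduced in the same rounds. So induction gives the following.

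\begin{corollary}\label{rounds}
Disjoint pieces that have $(g,d)$-decompositions into tiles, and whose closures miss $\partial F$, can be reduced together in $O(gd)$ rounds.
\end{corollary}

\subsection{Sweeping across the disc}

\begin{lemma}\label{sweep}
Let $F$ be a rectangular disc that admits no cancellation, and let $y$ be an edge of $\partial F$. Tiles can be removed one at a time, until only the tile containing $y$ is left, so that each stage is a disc of perimeter at most $|\partial F|+2$.
\end{lemma}

\begin{proof}
At every stage $Y$, each 2-valent interior vertex has both opposite vertices on $\partial Y$. We remove one or two tiles without increasing the perimeter. Among properly embedded edge paths of length at most two, choose a path $\gamma$ that cuts off a minimal disc $Y'$ not containing $y$. If there is none, put $Y'=Y$ and $\gamma=y$.

If $Y'$ has a 2-valent interior vertex, minimality forces the paths $s_1\theta_1s_2$ and $s_1\theta_2s_2$ to lie in $\partial Y'$. So $Y'$ consists of two tiles, which we remove in turn, keeping the one containing $y$ if $Y'=Y$.

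Otherwise, by the Gauss--Bonnet formula, $Y'$ has at least four boundary vertices that lie in only one of its tiles. One of these is not on $\gamma$. Its tile has two consecutive edges on $\partial Y$. By minimality, this tile is all of $Y$ or meets $\partial Y$ in a single arc. In the second case we remove it.
\end{proof}

\section{Sliding across a disc}\label{sliding}

Let $L$, $J$ and $\beta$ be as in Theorem \ref{slide}.

\subsection{A normal sphere}
Add at most $c$ curls to make the writhe of $J$ zero. Let $B$ be the blackboard annulus along $J$, on the side away from $\beta$. We may assume that $B$ is a collar of the given disc. Indeed, the two collars give curves of the same slope on the boundary of a neighbourhood of $J$ punctured by $\beta$, and such curves are isotopic.

Take a small disc about each crossing, one across each crossingless component, and one with $\beta$ in its boundary. Join them by a tree of bands in the regions of the diagram. The boundary of the resulting disc is our binding $S^1_\phi$. The arcs outside it lie in one page. The over-arcs and the other arcs inside lie in two more. Lower the two arcs of $L$ at the end of $\beta$ into two further pages, below the plane. Now $B$ is a union of quadrilaterals in pages, joined along segments of the binding.

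Mark the points of $L$ and $\partial B$ on the binding. Add two marked points to each complementary segment, other than $\beta$ and the segments in $B$. Call the points of $L$ and the ends of $\beta$ \emph{special}. In each of the five pages, triangulate the resulting polygon so that the arcs of $L\cup\partial B$ are diagonals and every other diagonal has a non-special end. Fix two adjacent added points $a,b$, and include a sixth page triangulated by the fan from $b$.

Each of these triangulations is converted to the fan from $a$ by $O(c)$ flips: always flip the diagonal opposite $a$ in the leftmost triangle at $a$ where this is possible. Pass from each page to the next through this fan. Every diagonal is eventually flipped. So layering one tetrahedron for each flip gives a triangulation of $S^3$ with $O(c)$ tetrahedra, in which $L$, $\beta$ and $B$ are simplicial.

Consider the class of spheres that miss $L\cup\beta$ and meet $B$ transversely in a fixed normal core curve, crossing each interior edge of $B$ once. The boundary of a neighbourhood of the disc inside this core is such a sphere. Normalisation preserves the class, provided that after a compression we keep the component containing the core. Let $\Sigma$ be minimal in the class.

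\begin{lemma}\label{sphere}
For $\Sigma$, the set $\Omega_1$ misses the core and its components are open discs. Moreover, $\Sigma$ has $2^{O(c)}$ cells.
\end{lemma}

\begin{proof}
A cell touching the core meets an edge of weight one, so it is alone in its stack. Hence each end of a wall bounds a disc in one of the hemispheres. These two discs are not nested, as in Lemma \ref{holes}. Exchanging them preserves the class, and the guts along the core lie outside the region between them. So Lemma \ref{exchange} proves the first claim.

We next show that $\Sigma$ is a vertex surface (compare \cite{JT}). Let $z$ be an integer solution of the matching equations, supported on the cell types of $\Sigma$. For large $m$, consider the normal surface $S=m\Sigma+z$. Let $\Delta\times I$ be a component of the parallelity bundle of $\Sigma$. Along its connected frontier, the guts determine a space between consecutive sheets of $S$. Continue this space across $\Delta$. Its position in each stack differs from the position for $m\Sigma$ by an amount bounded independently of $m$. The positions at which other guts begin are at least $m$ sheets away in $m\Sigma$. So the continuation is never interrupted. Since $\Delta$ is a disc, it is well defined and ends on the frontier. Thus $S$ misses the guts and a copy of every $\Delta\times I$. What remains is a product neighbourhood of $\Sigma$, so $S$ and $z$ are multiples of $\Sigma$.

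Therefore $\Sigma$ spans the solution space with this support. It is primitive, since it meets an edge once. Cramer's rule and Hadamard's inequality bound its coordinates by $2^{O(c)}$.
\end{proof}

\subsection{Making the sphere rectangular}
Restore the pages, so that each triangle persists for an interval of values of $\theta$. The sphere meets each page in arcs, called \emph{leaves}. It has one saddle for each square that separates the two diagonals of a flip.

A leaf may cross many triangles. We prevent this by finger moves, as in \cite{DP1}. Assign each diagonal that meets $\Sigma$ to a non-special end $u$. Replace $u$ by an interval of the binding, with one small slot for each diagonal assigned to it, ordered by their other ends. Push the points of $\Sigma$ on a diagonal along it and through its slot. Each becomes two points of the binding. While the diagonal is present, these are ends of the normal arcs on its two sides. At other times they are joined by a \emph{short leaf}. The transitions are saddles. Now each normal arc is a leaf by itself.

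Next choose a \emph{centre} in each page, varying continuously. The centres form the circle $S^1_\theta$. Separate the saddles and the arcs of $L$ into distinct pages, and let the centre pass through each of them in turn. Also let it cross every normal arc and every short leaf at least once. With our order of flips, this can be done by entering each triangle, and crossing each of these leaves, a bounded number of times. Here we use that the saddles of one parallel family occur successively in the same region of the page.

The rows are the points of $\Sigma$ on the binding, and the columns are the pages whose centres lie on $\Sigma$. The leaves through these centres divide $\Sigma$ into square tiles. Each tile is swept out by a leaf with fixed ends over an interval of pages. Its rectangle is the product of this interval and the arc of the binding that the leaf cuts off from the centre. Condition (R1) holds by construction. Condition (R2) holds because a leaf or arc of $L$ through the centre is not cut off from the centre by any other leaf.

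For each normal arc and each short leaf, choose one time at which the centre crosses it. For arcs in $B$, choose a time at the page containing that part of $B$. We obtain edge paths of length two. They form a copy of the 1-skeleton of the normal cell structure, except that each vertex on a diagonal is stretched into a short leaf. Each normal cell is a union of $O(1)$ tiles.

The core becomes an edge cycle of length $O(c)$. It follows the original core, apart from small detours through slots. Let $s_0$ be its vertex next to $\beta$. Of the two hemispheres, let $F$ be the one whose leaves at $s_0$ lie above the plane of the diagram. Slide the end of $\beta$ on $L$ along the binding to $s_0$, passing no other vertex. Then $F$ is a rectangular disc carrying $L$. Tame isotopies relate the grid links $L$ and $L\#\partial F$ to the two diagrams in Theorem \ref{slide}.

\subsection{Counting the moves}

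\begin{proof}[Proof of Theorem \ref{slide}]
By Lemma \ref{sphere}, Section \ref{cuts} applies to the two sides of the two hemispheres, with $e=O(c)$ and $\log W=O(c)$. Remove from $F$ the $O(c)$ closed normal cells that touch the core. What remains is a union of pieces of total perimeter $O(c)$, whose closures miss $\partial F$. By Proposition \ref{decomp}, each has an $(O(c),O(c))$-decomposition. Since each normal cell consists of boundedly many tiles, the same is true for the tiling.

By Corollary \ref{rounds}, these pieces can be reduced in $O(c^2)$ rounds. The disc then has $O(c^2)$ tiles. So $O(c^2)$ further rounds leave no cancellation possible. The grid link $L\#\partial F$ has $O(c)$ points throughout. By Proposition \ref{round}, all these rounds cost $O(c^5)$ Reidemeister moves.

Apply Lemma \ref{sweep} with an edge $y$ at $s_0$. By (R2), each rectangle spans a tetrahedron of the join whose interior misses the link. So removing a tile changes $L\#\partial F$ by a tame isotopy of boundedly many arcs, which costs $O(c^2)$ moves. Sliding across the last tile leaves $L$. The sweep costs $O(c^4)$ moves in total.

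Finally, reverse all the rounds for the grid link $L$ alone, at a cost of $O(c^5)$ moves, and return to its original diagram. Every link in this process consists of $O(c)$ arcs, so every diagram has $O(c^2)$ crossings.
\end{proof}

\section{From the isotopy to Reidemeister moves}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
There are finitely many diagrams of $K$ with a given number of crossings. So it suffices to convert a diagram $D$ with $c\geq1$ crossings into one with boundedly many crossings.

Suppose first that $K$ is non-split. Thicken the complex $X$ of Proposition \ref{short} to a handle structure of $S^3$. The link $K$ runs through its 0-handles and along cores of its 1-handles. By \cite[Proposition 16.1]{L}, it can be moved into one 0-handle by a sequence of the following operations:
\begin{enumerate}
\item an isotopy that preserves the handles and keeps the link parallel to the cores of the 1-handles;
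\item sliding a small loop of the link along a 1-handle;
\item sliding a short arc in a 0-handle across a 2-handle.
\end{enumerate}
Fix such a sequence, independently of $D$.

Place $X$ as in the definition of shortness. There are finitely many combinatorial possibilities for $R$ over each simplex of the projection sphere. Choose a model for each, in order of dimension. We obtain a projection of $P$ that extends $D$ and has $O(c)$ crossings. The faces make $O(c)$ half twists about the edges of $P$, and $X$ has one of finitely many forms near each vertex of $P$. Take the 0-handles to be small and the 1-handles to be thin. Then every link in the fixed sequence has a diagram with $O(c)$ crossings.

An operation of type (1) or (2) changes bounded tangles in the 0-handles, and slides a bounded braid or loop along 1-handles. This costs $O(c)$ moves. An operation of type (3) is a band sum with the boundary of a disc parallel to the core of a 2-handle. The interior of this disc misses the link and the band. After boundedly many moves in the 0-handle, the band is flat and has no crossings. So Theorem \ref{slide} realises the operation by $O(c^5)$ moves. The last diagram lies over one 0-handle and has boundedly many crossings.

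Now let $K$ be split. Write it as a distant union $K_1\sqcup K'$, with $K_1$ non-split. Build $\calT$ from the whole diagram. Carry out Section \ref{hier} for $K_1$, with each class of surfaces defined by ignoring $K'$ and then restricted to its members that miss $K'$. The edges of $K'$ have weight zero and lie in the guts, so normalisation and the exchanges of Section \ref{normal} preserve these classes. The classes are non-empty, because $K'$ always lies in a union of balls disjoint from $X$. This holds initially, and it persists when an incompressible surface is added or a system of discs is replaced: surger the boundary spheres along innermost discs in that surface.

Thus all the 2-handles miss $K'$. The argument above shrinks $K_1$ to a small diagram with boundedly many crossings, and leaves the diagram of $K'$ unchanged. Repeat this for each of the other non-split parts of $K$.
\end{proof}

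\end{document}
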